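# Uniform logarithmic Sobolev inequalities for Coulomb gases in every dimension and at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mean-field Coulomb gas satisfies a logarithmic Sobolev inequality with a constant independent of the number of particles. This holds on $\mathbb R^d$ and on $\mathbb T^d$, for every $d\ge2$, at every temperature, and for a broad class of nonconvex confinements. It also holds for the Riesz gases with $0\le s\le d-2$ and for the modulated Gibbs measures of Rosenzweig and Serfaty. The first step is an approximate tensorization of entropy, valid for all $0\le s<d$. We derive it from a version for singular kernels of Zhang's Lipschitz hierarchy for conditional laws.

## 1. Introduction

Let $g(x)=|x|^{-s}/s$ for $0<s<d$, and $g(x)=-\log|x|$ for $s=0$. The Coulomb case is $s=d-2$. For $\beta>0$, the mean-field Riesz gas is the probability measure

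$$P_N(dx)\propto\exp\Big(-\sum_{i=1}^NV(x_i)-\frac\beta N\sum_{i<j}g(x_i-x_j)\Big)dx\qquad\text{on }(\mathbb R^d)^N.\tag{1.1}$$

Does $P_N$ satisfy a logarithmic Sobolev inequality (LSI) uniformly in $N$? Such an inequality gives an $N$-independent rate of entropy decay for the Langevin dynamics. Rosenzweig and Serfaty [RS] call this a well-known open problem. A "modulated" version of it is the main hypothesis in their theorem on generation of chaos.

### Previous results

For smooth positive-definite interactions, uniform LSIs are due to Wang [W] and to Chewi, Nitanda and Zhang [CNZ]. For ordered particles in dimension one they follow from convexity [CL, RS]. For singular kernels in $d\ge2$, the best results I know are the following.

- Rosenzweig [R] proved the uniform LSI at every $\beta$ for the planar Coulomb gas with isotropic quadratic confinement. His proof relies on planar and complex-analytic structure.
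- Becker and Menegaki [BM] proved a uniform Poincaré inequality for the Coulomb gas in $\mathbb R^d$, with quadratic confinement and small coupling.
- Guillin, Liu, Nectoux and Wu [GLNW] proved the uniform LSI at small coupling for the Coulomb gas on $\mathbb T^2$ and $\mathbb T^3$, and for $0<s\le1$ on $\mathbb T^3$.

The LSI proofs in [R, GLNW] compare $P_N$ with a product measure through a partition function bound. This needs $g\in L^2_{\rm loc}$, that is, $s<d/2$. As [GLNW] explain, it fails for Coulomb gases in $d\ge4$. The paper [R] also announces a programme on the range $s<d/2$, and forthcoming work with Delgadino and Gvalani removing the small-coupling condition from the Poincaré inequality of [BM].

### New results

Write $\langle x\rangle=(1+|x|^2)^{1/2}$. We assume that $V=V_0+V_1$, with $V_0\in C^2$ and $V_1$ measurable, and that for some $p\ge2$ and $L\ge1$,

$$x\cdot\nabla V_0\ge |x|^p/L-L,\qquad |V_0|\le L\langle x\rangle^p,\qquad \Delta V_0\le L\langle x\rangle^{p-1},\qquad |V_1|\le L.\tag{V}$$

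No convexity or smallness is required.

**Theorem 1.** *Let $d\ge2$, $0\le s\le d-2$ and $\beta>0$, and assume (V). There is $C=C(d,s,\beta,p,L)$ such that, for all $N\ge2$ and all bounded Lipschitz $f$,*

$$\operatorname{Ent}_{P_N}(f^2)\le C\int|\nabla f|^2\,dP_N .$$

*The same holds on $\mathbb T^d$, with the periodic Riesz kernel and any measurable $V$ with $|V|\le L$.*

The function $f$ need not be symmetric. To my knowledge, Theorem 1 gives the first uniform LSI for the Coulomb gas in $\mathbb R^3$, and the first in any dimension $d\ge4$, even at small coupling. It also removes the smallness condition from the LSI of [GLNW] and the restriction to quadratic confinement in [R].

The modulated Gibbs measure $\mathbb Q_{N,\beta}(\mu)$ of [RS] is (1.1) with confinement $-\log\mu-\beta g*\mu$.

**Corollary 2.** *Let $d,s,\beta$ be as in Theorem 1, and let $\mu$ be a probability density such that $-\log\mu$ satisfies (V). Then $\mathbb Q_{N,\beta}(\mu)$ satisfies an LSI with a constant depending only on $d,s,\beta,p,L$.*

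The first half of the proof is a general result. Let $(\mathcal X,\nu)$ be a standard probability space, and let $K:\mathcal X^2\to[0,\infty]$ be symmetric and measurable. Assume:

- **(K1)** $\sup_x\int K(x,y)\mathbf 1_{K(x,y)>M}\,\nu(dy)\le\omega(M)<\infty$ for all $M\ge0$, where $\omega(M)\to0$ as $M\to\infty$.
- **(K2)** $\iint K(x,y)\phi(x)\phi(y)\,d\nu\,d\nu\ge0$ for all bounded $\phi$ with $\nu(\phi)=0$.

Write $\operatorname{Ent}_i$ for entropy under the conditional law of $x_i$ given the other coordinates.

**Theorem 3.** *There are $N_0$ and $C_0$, depending only on $\omega$, such that for $N\ge N_0$ the measure $P\propto\exp(-\frac1N\sum_{i<j}K(x_i,x_j))\,\nu^{\otimes N}$ satisfies*

$$\operatorname{Ent}_P(f)\le C_0\sum_{i=1}^N\mathbb E_P\operatorname{Ent}_i(f)\qquad\text{for all bounded }f\ge0 .$$

*This applies to (1.1), under (V), for every $0\le s<d$ and every $\beta>0$.*

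I do not prove the gradient LSI for $d-2<s<d$, and the constants are not uniform as $\beta\to\infty$.

### Method

The starting point is Zhang's proof of sharp propagation of chaos in Rényi divergence [Z], which builds on Lacker's hierarchy [La]. Zhang uses a hierarchy over conditioned systems to show that the conditional law of one particle is $O(1/N)$-Lipschitz in the conditioning particles. This yields exponential moments, and the Donsker–Varadhan inequality turns them into errors that can be absorbed.

His hierarchy contracts because the interaction is smooth and weak. We run the hierarchy only on the singular part of the kernel, which is small in $L^1$ at every temperature. The bounded part is controlled by positive definiteness, through Oppenheim's trickle-down argument [O]. (Positive definiteness was used for Glauber spectral gaps in [KKO].) We then use the Lipschitz bound to tensorize entropy.

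It remains to bound the one-particle entropies. A worst-case bound should not be expected, since the other particles can form a Faraday cage in which the potential is large and the force is small. We instead prove a one-particle inequality with errors supported on crowded regions, and control the sum of these errors by many-body estimates.

Write $D(\cdot\|\cdot)$ for relative entropy. We use the following standard facts; the second is Rothaus' lemma [BGL, Lemma 5.1.4]:

$$\mathbb E_FY\le D(F\|P)+\log\mathbb E_Pe^Y,\tag{DV}$$

$$\operatorname{Ent}_\mu(f^2)\le\operatorname{Ent}_\mu((f-a)^2)+2\mu((f-a)^2)\qquad(a\in\mathbb R).\tag{Ro}$$

## 2. Proof of Theorem 3

In this section constants depend only on $\omega$, and $N$ is large in terms of $\omega$. Put $b=\omega(0)$, $B=be^b$ and $Km(x)=\int K(x,y)\,m(dy)$.

A *system* is a pair $(n,m)$, where $1\le n\le N$ and $m$ is a finitely supported nonnegative measure of mass at most $1-n/N$. Its law is

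$$P_{n,m}\propto\exp\Big(-\sum_{i\le n}Km(x_i)-\frac1N\sum_{i<j\le n}K(x_i,x_j)\Big)\nu^{\otimes n}.$$

Conditioning on $x_1=y$ gives the system $(n-1,m+\delta_y/N)$. By Jensen's inequality the normalizing constant is at least $e^{-bn}$, so

$$P_{n,m}\le e^{bn}\exp\Big(-\frac1N\sum_{i<j\le n}K(x_i,x_j)\Big)\nu^{\otimes n}.\tag{2.1}$$

Let $\nu_m\propto e^{-Km}\nu$. The law of one particle given all the others is $\nu_{m+m'}\le e^b\nu$, where $m'$ has mass less than $n/N$. Since $\nu_m(Km')\le Bn/N$, Jensen's inequality gives

$$e^{-Km'}\nu_m\le\nu_{m+m'}\le e^{Bn/N}\nu_m .$$

Let $\pi$ be the one-particle marginal of $P_{n,m}$, and let $\pi'$ be the law of one particle given any subset of the others. Averaging over $m'$, and using $\mathbb E\,Km'(x)\le Bn/N$ with Jensen's inequality, we get

$$\pi'\le e^b\nu,\qquad \pi'\le e^{Bn/N}\nu_m,\qquad \pi\ge e^{-Bn/N}\nu_m.\tag{2.2}$$

For $n\ge2$ define a self-adjoint contraction on $L^2(\pi)$ by

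$$T\phi(y)=\mathbb E[\phi(x_2)\mid x_1=y]-\pi(\phi).$$

For $n=1$ put $T=0$. With $S_\phi=\sum_{i\le n}\phi(x_i)$, exchangeability gives, for bounded $\phi$ and $k\in L^1(\pi)$,

$$\operatorname{Cov}(S_\phi,S_k)=n\int\big(\phi-\pi(\phi)+(n-1)T\phi\big)\,k\,d\pi.\tag{2.3}$$

**Lemma 4.** *In every system, $\operatorname{Var}(S_\phi)\le2n\|\phi\|_\infty^2$.*

*Proof.* By (2.3) it suffices to show that $T\le\theta_n:=1/(2N-n+2)$ as a quadratic form. Let $\phi$ be bounded with $\pi(\phi)=0$.

First let $n=2$. Put $\mathcal B(\phi,\phi')=\iint e^{-K/N}\phi(x)\phi'(y)\,d\nu_m\,d\nu_m$ and $\phi_0=\phi-\nu_m(\phi)$. Since $\mathcal B(\phi,1)=0$, we have $\mathcal B(\phi,\phi)\le\mathcal B(\phi_0,\phi_0)$. Write

$$e^{-K/N}=1-K/N+J,\qquad 0\le J\le\min(K/N,K^2/N^2).$$

In $\mathcal B(\phi_0,\phi_0)$ the first term contributes zero, and the second is nonpositive by (K2). The Schur test for $J$ gives

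$$\mathcal B(\phi,\phi)\le\big(M^2/N^2+e^b\omega(M)/N\big)\,\nu_m(\phi^2).$$

With $M=N^{1/4}$ the bracket is $o(1/N)$. Also $\mathcal B(1,1)\ge e^{-B}$ and $\nu_m\le e^B\pi$. Hence $\langle\phi,T\phi\rangle=\mathcal B(\phi,\phi)/\mathcal B(1,1)\le\theta_2\|\phi\|^2$ for large $N$.

For $n\ge3$, condition on $x_3$ and use the induction hypothesis:

$$\langle\phi,T\phi\rangle=\mathbb E\operatorname{Cov}(\phi(x_1),\phi(x_2)\mid x_3)+\|T\phi\|^2\le\theta_{n-1}\big(\|\phi\|^2-\|T\phi\|^2\big)+\|T\phi\|^2 .$$

So every spectral value $t$ of $T$ satisfies $t(1-t)\le\theta_{n-1}(1-t^2)$. Thus $t=1$ or $t\le\theta_{n-1}/(1-\theta_{n-1})=\theta_n$.

If $1$ were in the spectrum it would be isolated, hence an eigenvalue. Its centered eigenfunction would satisfy $\phi(x_1)=\phi(x_2)$ almost surely. This is impossible, because the law of $(x_1,x_2)$ is equivalent to $\nu^{\otimes2}$. ∎

**Lemma 5 (Lipschitz hierarchy).** *There is $A\ge1$ such that, in every system, $T$ has norm at most $A/N$ on both $L^\infty$ and $L^2(\pi)$.*

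*Proof.* Let $a_n$ be the supremum of $N\|T\|_{\infty\to\infty}$ over systems with $n$ particles, so $a_1=0$. Fix $M$ with $4e^b\omega(M)\le1$. Let $n\ge2$, $|\phi|\le1$ and $y\in\mathcal X$.

We switch on the conditioning particle gradually, in the spirit of [MP]. For $0\le t\le1$, let $\pi_t$ be the marginal of the system $(n-1,m+t\delta_y/N)$. Then $\pi_1(\phi)=\mathbb E[\phi(x_2)\mid x_1=y]$, the measure $\pi_0$ does not depend on $y$, and

$$N\frac d{dt}\pi_t(\phi)=-\frac1{n-1}\operatorname{Cov}_t\big(S_\phi,S_{K(y,\cdot)}\big).$$

Split $K=K\mathbf 1_{K\le M}+K\mathbf 1_{K>M}$. Use Cauchy–Schwarz and Lemma 4 for the first part, and (2.2)–(2.3) for the second. This gives

$$N|\pi_1(\phi)-\pi_0(\phi)|\le2M+e^b\omega(M)(2+a_{n-1}).$$

Centering in $y$ costs a factor $2$, so $a_n\le4M+1+a_{n-1}/2$. Hence $a_n\le A:=8M+2$. By self-adjointness the same bound holds on $L^1(\pi)$, and by interpolation on $L^2(\pi)$. ∎

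**Lemma 6.** *Let $F$ be a probability measure on $\mathcal X^n$ with marginals $F_k$, and suppose $D:=D(F\|P_{n,m})<\infty$. Then*

$$\sum_{k=1}^nD(F_k\|\pi)\le\big(1+C\sqrt{n/N}\big)D .$$

*Proof.* Let $\pi^k$ and $F^k$ be the laws of $x_k$ given $x_1,\dots,x_{k-1}$ under $P_{n,m}$ and $F$. Put $D_k=\mathbb E_FD(F^k\|\pi^k)$, so that $\sum_kD_k=D$.

Fix $k$ and write $\rho=\mathbb E_F\pi^k=(1+u)\pi$. By joint convexity, $D(F_k\|\rho)\le D_k$. By (2.2), $0\le1+u\le e^{2Bn/N}$. We claim that

$$\pi(u^2)\le CD/N.\tag{2.4}$$

Under $P_{n,m}$, consider the martingale $M_j=\mathbb E[u(x_k)\mid x_1,\dots,x_j]$ for $0\le j<k$. It satisfies $M_0=0$ and $\mathbb E_FM_{k-1}=\rho(u)=\pi(u^2)$. Its $j$-th increment is $(Tu)(x_j)$, where $T$ is the operator of the system conditioned on $x_1,\dots,x_{j-1}$.

By Lemma 5 and (2.2), this increment is bounded by $Ae^{2B}/N$ and has conditional variance at most $A^2e^{2B}\pi(u^2)/N^2$. Take $t=1/(2A^2e^{2B})$ and use $e^z\le1+z+z^2$ for $|z|\le1$. Then

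$$\log\mathbb E\,e^{tNM_{k-1}}\le nt^2A^2e^{2B}\pi(u^2)\le tN\pi(u^2)/2 .$$

By (DV), $tN\pi(u^2)\le D+tN\pi(u^2)/2$, which proves (2.4).

Now let $\alpha=\sqrt{N/n}\ge1$. Taylor's formula and the upper bound on $1+u$ give $(1+u)^{1+\alpha}\le1+(1+\alpha)u+C\alpha^2u^2$. Apply (DV) to $\alpha\log(1+u)$ with reference measure $\rho$:

$$\begin{aligned}D(F_k\|\pi)&=D(F_k\|\rho)+\int\log(1+u)\,dF_k\\&\le\Big(1+\frac1\alpha\Big)D_k+\frac1\alpha\log\pi\big((1+u)^{1+\alpha}\big)\le\Big(1+\frac1\alpha\Big)D_k+\frac{C\alpha D}N .\end{aligned}$$

Summing over $k$ proves the lemma. ∎

We conclude by the usual induction on the number of free particles [LY, AJKPV]. Let $C_n$ be the best constant in the inequality of Theorem 3 over all systems with $n$ particles, so $C_1=1$. Sum over $k$ the identity

$$\operatorname{Ent}f=\operatorname{Ent}\big(\mathbb E[f\mid x_k]\big)+\mathbb E\operatorname{Ent}(f\mid x_k).$$

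Lemma 6 gives

$$\big(n-1-C\sqrt{n/N}\big)\operatorname{Ent}f\le(n-1)C_{n-1}\sum_i\mathbb E\operatorname{Ent}_if .$$

For large $N$ it follows that $C_n\le C_{n-1}\exp(C'/\sqrt{nN})$ for $2\le n\le N$. Since $\sum_{n\le N}(nN)^{-1/2}\le2$, we obtain $C_N\le e^{2C'}$.

**Application to (1.1).** For $s>0$ put $K(x,y)=\beta g(x-y)$. For $s=0$ put

$$K(x,y)=\beta\log\frac{\langle x\rangle\langle y\rangle}{|x-y|}\ge0,$$

and replace $V_0$ by $V_0-\beta(1-1/N)\log\langle x\rangle$. This leaves $P_N$ unchanged, and (V) still holds with a constant independent of $N$. For $s=0$ we also have

$$K(x,y)\le C\big(\min(\langle x\rangle,\langle y\rangle)+\log_+|x-y|^{-1}\big).\tag{2.5}$$

Take $\nu\propto e^{-V}dx$. Integrating (V) along rays gives $V_0\ge c|x|^p-C$. So $\nu\le Ce^{-c|x|^p}dx$, and (K1) follows from $s<d$.

Condition (K2) follows from positive definiteness of Gaussian kernels and the formulas

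$$|x|^{-s}=c_s\int_0^\infty t^{s/2-1}e^{-t|x|^2}dt,\qquad-\log|x|=\frac12\int_0^\infty\big(e^{-t|x|^2}-e^{-t}\big)\frac{dt}t .$$

This completes the proof of Theorem 3. ∎

## 3. A one-particle inequality

From now on $d\ge2$, $0\le s\le d-2$ and $P=P_N$, with $K,V_0,\nu$ as just defined. Sections 3 and 4 prove the following.

**Proposition 7.** *For every $\varepsilon>0$ there is $C_\varepsilon$, independent of $N\ge2$, such that for all bounded Lipschitz $f$,*

$$\sum_i\mathbb E_P\operatorname{Ent}_i(f^2)\le C_\varepsilon\,\mathbb E_P|\nabla f|^2+\varepsilon\big(\operatorname{Ent}_P(f^2)+\mathbb E_Pf^2\big).$$

Fix a small power of two $\delta$, and put

$$R_0=\delta^{-d},\qquad\gamma=2/d,\qquad\kappa=d(p+1).$$

The letters $\lambda\le\delta$ and $R\ge R_0$ range over powers of two. Constants $c$, $C$ and those implicit in $\lesssim$ depend only on $d,s,\beta,p,L$. In particular they do not depend on $\delta$, whereas $C_\delta$ may. For a cube $Q$, we write $kQ$ for its concentric dilate.

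Fix $i$ and the positions $x_j$ for $j\ne i$. Put

$$m=\frac1N\sum_{j\ne i}\delta_{x_j},\qquad U=Km,\qquad\Phi=V_0+U,\qquad G=(d-2-s)\,|\cdot|^{-s-2}*m\ge0 .$$

The conditional law of $x_i$ is $\mu_i\propto e^{-\Phi-V_1}dx$. By Jensen's inequality, $Z=\int e^{-\Phi}dx$ satisfies $c\le Z\le C$. Away from the points $x_j$,

$$|\nabla U|\lesssim1+|\cdot|^{-s-1}*m,\qquad\Delta\Phi\le C\langle x\rangle^{p-1}-\beta G.\tag{3.1}$$

### The ground-state transform

This transform was applied to Coulomb conditionals in [BM]. For bounded Lipschitz $h$, set

$$\varphi=he^{-\Phi/2},\qquad\Gamma(\varphi)=|\nabla\varphi|^2+(|\nabla\Phi|^2+G)\varphi^2 .$$

If $\chi$ is Lipschitz with compact support, or if $\chi=1$, then

$$\int\chi^2\,\Gamma(\varphi)\lesssim\int\chi^2|\nabla h|^2e^{-\Phi}+\int\big(|\nabla\chi|^2+\chi^2\langle x\rangle^{p-1}\big)\varphi^2.\tag{3.2}$$

To see this, start from

$$|\nabla h|^2e^{-\Phi}=|\nabla\varphi|^2+\tfrac14|\nabla\Phi|^2\varphi^2+\tfrac12\nabla(\varphi^2)\cdot\nabla\Phi .$$

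Multiply by $\chi^2$ and integrate the last term by parts outside balls of radius $r$ around the $x_j$. The boundary terms vanish as $r\to0$, because $|\nabla\Phi|=O(r^{1-d})$ and $\varphi\to0$ there. Now use (3.1) and $|\chi\nabla\chi\cdot\nabla\Phi|\le\frac18\chi^2|\nabla\Phi|^2+2|\nabla\chi|^2$. The case $\chi=1$ follows by exhaustion.

### The error terms

We define nonnegative functions $U^\flat$ and $U^\sharp$ such that

$$U\lesssim R_0+\langle x\rangle+G+U^\flat+U^\sharp,\qquad\int U^\flat\xi^2\lesssim\|\xi\|_{H^1}^2,\qquad\int U^\sharp dx\lesssim1.\tag{3.3}$$

If $s<d-2$, take $U^\flat=U^\sharp=0$. This works because $K(x,y)\lesssim\langle x\rangle+|x-y|^{-s-2}$.

If $d=2$, take $U^\sharp=0$ and $U^\flat=(\log_+|\cdot|^{-1})*m$. This function is bounded in $L^2$, so (3.3) follows from (2.5) and $H^1\subset L^4$.

If $s=d-2\ge1$, put $u_Q=\lambda^{-s}m(3Q)\mathbf 1_Q$ for each dyadic cube $Q$ of side $\lambda\le\delta$. Then $U\lesssim\delta^{-s}+\sum_Qu_Q$. Let $U^\sharp$ be the sum of $u_Q$ over the cubes satisfying

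$$m(5Q)\ge\lambda^{s-\gamma},\tag{3.4}$$

and let $U^\flat$ be the sum over the remaining cubes.

At scale $\lambda$, the total integral of the $u_Q$ is $O(\lambda^2)$, and the contribution to $U^\flat$ is bounded pointwise by $\lambda^{-\gamma}$. The integral of the $(d/2)$-th power of this contribution is therefore $O(\lambda^{2-\gamma(d/2-1)})=O(\lambda)$. Summing over scales gives $\|U^\flat\|_{d/2}\lesssim1$, and (3.3) follows from Sobolev's inequality.

In all cases let $A_R=\{R\le|x|<2R\}$, and define

$$W=\sum_RR^p\,\mathbf 1_{A_R}\,\mathbf 1\big\{m(|y|\ge R/8)\ge R^{-\kappa}\big\},\qquad\Xi=W+U^\sharp .$$

**Lemma 8.** *For all sufficiently small $\delta$ and all bounded Lipschitz $f$ on $\mathbb R^d$,*

$$\operatorname{Ent}_{\mu_i}(f^2)\le C_\delta\,\mu_i(|\nabla f|^2)+C\mu_i(\Xi f^2)+C\mu_i(\Xi)\,\mu_i(f^2).$$

*Proof.* Since $V_1$ is bounded, the Holley–Stroock comparison lets us replace $\mu_i$ by $\mu=Z^{-1}e^{-\Phi}dx$. We may assume $f$ is not constant. Let $h=f-a$, with $a$ to be chosen, and $\varphi=he^{-\Phi/2}$. Put

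$$\mathcal E=\int|\nabla f|^2e^{-\Phi},\qquad\mathcal N=\int\Gamma(\varphi)+\int\langle x\rangle^p\varphi^2 .$$

By (3.2), $\mathcal N<\infty$. The embedding $H^1\subset L^{2d/(d-1)}$ gives, for every measurable set $S$,

$$\int_S\varphi^2\lesssim|S|^{1/d}\mathcal N.\tag{3.5}$$

*Step 1: tails.* A related argument appears in [R]. Suppose $m(|y|\ge R/8)<R^{-\kappa}$. Since $s+1<d$, (3.1) and Markov's inequality show that $|\nabla U|\le C$ on $A_R$ outside a set of measure $O(R^{-\kappa})$. Outside that set, $|\nabla\Phi|^2\gtrsim R^{2p-2}\ge R^p$ by (V). With (3.5) we obtain

$$R^p\int_{A_R}\varphi^2\lesssim\int_{A_R}\Gamma(\varphi)+\mathcal N/R .$$

On the other shells, $W=R^p$. Sum over $R$ and apply (3.2) with $\chi=1$. Absorb $\mathcal N/R_0$, and absorb the term $\langle x\rangle^{p-1}$ by Young's inequality. For every choice of $a$, this gives

$$\mathcal N\lesssim\mathcal E+\int W\varphi^2+R_0^p\int\varphi^2.\tag{3.6}$$

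*Step 2: choice of $a$.* We claim that for every $\eta>0$ one can choose $a$ so that

$$\int\varphi^2\le\eta\,\mathcal N+C_\eta\mathcal E.\tag{3.7}$$

Choose a centered ball $\mathbb B$ with $\langle x\rangle^{-p}\le\eta/2$ outside it. Let $a$ be a median of $f$ for Lebesgue measure on $\mathbb B$. We have $\|U\|_{W^{1,1}(\mathbb B)}\le C_{\mathbb B}$, uniformly in $m$.

For $t,M>0$, each function $v_\pm=\min\big(h_\pm,\,t(1-U/M)_+\big)$ vanishes on at least half of $\mathbb B$. The $L^1$ Poincaré inequality gives

$$\int_{\mathbb B}v_\pm\le C_{\mathbb B}\Big(\int_{\mathbb B\cap\{U<M\}}|\nabla f|+\frac tM\Big)\le C_{\mathbb B}\Big(e^{M/2}\sqrt{\mathcal E}+\frac tM\Big).$$

On $\{|h|>t,\ U\le M/2\}$ we have $v_++v_-\ge t/2$. Also $|\mathbb B\cap\{U>M/2\}|\le C_{\mathbb B}/M$. Taking $t=Me^{M/2}\sqrt{\mathcal E}$, we find that $|\mathbb B\cap\{|h|>t\}|\le C_{\mathbb B}/M$. By (3.5),

$$\int\varphi^2\le Zt^2+C(C_{\mathbb B}/M)^{1/d}\mathcal N+\eta\,\mathcal N/2 .$$

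A large $M$ gives (3.7). Choosing $\eta$ to be a small multiple of $R_0^{-p}$ and using (3.6), we get

$$\mathcal N+R_0^p\int\varphi^2\le C_\delta\mathcal E+C\int W\varphi^2.\tag{3.8}$$

*Step 3: entropy.* We have

$$Z\operatorname{Ent}_\mu(h^2)=\int\varphi^2\log\frac{\varphi^2}{\|\varphi\|_2^2}+\int(V_0+U+\log Z)\varphi^2 .$$

The first integral is $\lesssim\|\varphi\|_{H^1}^2$ by the inequalities of Jensen and Sobolev. By (V) and (3.3), the second is $\lesssim\mathcal N+R_0\int\varphi^2+\int U^\sharp\varphi^2$. Together with (Ro) and (3.8), this yields

$$\operatorname{Ent}_\mu(f^2)+R_0^p\int\varphi^2\le C_\delta\mathcal E+C\int\Xi\varphi^2 .$$

Finally, $h^2\le2f^2+2a^2$, $a^2\le2\mu(f^2)+2\mu(h^2)$ and $\mu(\Xi)\lesssim1$. Hence

$$\int\Xi\varphi^2\lesssim\mu(\Xi f^2)+\mu(\Xi)\mu(f^2)+\int\varphi^2 .$$

The last term is absorbed on the left when $R_0$ is large. ∎

## 4. Summing the errors

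We now attach the index $i$ to $m,U,G,W,U^\sharp$ and $\Xi$. Normalize $\mathbb E_Pf^2=1$ and put

$$F=f^2P,\qquad D=\operatorname{Ent}_P(f^2),\qquad I=\mathbb E_P|\nabla f|^2 .$$

Since $\mu_i(\Xi_i)$ does not depend on $x_i$, Lemma 8 gives

$$\sum_i\mathbb E_P\operatorname{Ent}_i(f^2)\le C_\delta I+C\,\mathbb E_F\sum_i\big(\Xi_i(x_i)+\mu_i(\Xi_i)\big).\tag{4.1}$$

We bound the last term by $I$ plus weighted counts of particles in crowded regions. We then show that these counts are small compared with $D+1$.

Let $n(S)$ be the number of particles in $S$. Define

$$n_R=n(\{|x|\ge R/8\}),\qquad\theta_R=\mathbf 1\{n_R\ge NR^{-\kappa}\},\qquad Y_R=\theta_Rn_RR^{p-1}.$$

When $s=d-2\ge1$, define also, with $Q$ ranging over dyadic cubes of side $\lambda$,

$$\theta_Q=\mathbf 1\{n(5Q)\ge\max(2,N\lambda^{s-\gamma})\},\qquad Y_\lambda=\sum_Q\theta_Q\sum_{j:\,x_j\in5Q}\big(1+\lambda^2\langle x_j\rangle^{p-1}\big).$$

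In the other cases put $Y_\lambda=0$.

Let $H=\sum_iV_0(x_i)+\frac1N\sum_{i<j}K(x_i,x_j)$ and $\psi=fe^{-H/2}$. Then $F=\psi^2\sigma$, where $\sigma$ is a constant multiple of $\prod_ie^{-V_1(x_i)}dx_i$. An inequality between nonnegative Lebesgue integrals in one variable transfers to $\sigma$ by Fubini's theorem, at the cost of a factor $e^{2L}$. Put

$$\Gamma_i=|\nabla_i\psi|^2+(|\nabla_iH|^2+G_i)\psi^2 .$$

Let $\chi=\chi(x_i)$ be a cutoff. Suppose $\theta\ge0$ does not depend on $x_i$ as long as $x_i\in\operatorname{supp}\chi$. Define

$$\mathcal R_i=\mathbb E_P\big[\theta\chi^2|\nabla_if|^2\big]+\mathbb E_F\big[\theta\big(|\nabla\chi|^2+\chi^2\langle x_i\rangle^{p-1}\big)\big].$$

Then (3.2), and (3.3) with $\xi=\chi\psi$, give

$$\int\theta\chi^2\Gamma_i\,d\sigma\lesssim\mathcal R_i,\qquad\mathbb E_F[\theta\chi^2U_i]\lesssim\mathcal R_i+\mathbb E_F\big[\theta\chi^2(R_0+U_i^\sharp)\big].\tag{4.2}$$

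### Crowded cubes

Here $s=d-2\ge1$, since otherwise $U_i^\sharp=0$. We use a local exclusion argument, as in the theory of Bose gases [LPS]. It rests on the observation that, as a function of $x_j$, the force on particle $i$ is a constant plus the field of a single charge.

**Lemma 9.** *Let $q$ be a cube of side $r$, and let $z\in q$, $v\in\mathbb R^d$, $\alpha>0$ and $\xi\in H^1(q)$. Then*

$$\mathcal J:=\int_q|\nabla\xi|^2+|v+\alpha\nabla g(x-z)|^2\xi^2\,dx\ \ge\ c_d\,\alpha r^{-d}\int_q\xi^2 .$$

*Proof.* Rescaling to $r=1$ replaces $\alpha$ by $\alpha r^{2-d}$, so we assume $r=1$.

Suppose first that $\alpha\ge1$. The map $x\mapsto\nabla g(x-z)=-(x-z)/|x-z|^d$ is injective. Its Jacobian has modulus $(d-1)|x-z|^{-d^2}\ge c$ on $q$. Hence the set where $|v+\alpha\nabla g(x-z)|^2\le\eta\alpha$ has measure $\lesssim(\eta/\alpha)^{d/2}$. By the inequalities of Hölder and Sobolev,

$$\int_q\xi^2\le\frac{\mathcal J}{\eta\alpha}+\frac{C\eta}\alpha\Big(\mathcal J+\int_q\xi^2\Big).$$

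A small $\eta$ proves the claim.

Suppose now that $\alpha<1$. Take a cube $q'\subset q$ containing $z$, of side $a=\alpha^{1/(d-2)}$. The first case, rescaled to $q'$, gives $\int_{q'}\xi^2\lesssim a^2\mathcal J$. Let $\bar\xi$ be the mean of $\xi$ on $q$. The Sobolev–Poincaré inequality on $q$ gives $\int_{q'}(\xi-\bar\xi)^2\lesssim a^2\mathcal J$. Therefore $\alpha\bar\xi^2=a^{d-2}\bar\xi^2\lesssim\mathcal J$. Since also $\int_q(\xi-\bar\xi)^2\lesssim\mathcal J$, the claim follows. ∎

**Lemma 10.** $\displaystyle\mathbb E_F\sum_i\big(U_i^\sharp(x_i)+\mu_i(U_i^\sharp)\big)\lesssim I+\delta+\sum_\lambda\mathbb E_FY_\lambda$.

*Proof.* Fix $Q$ of side $\lambda$. Fix the set of indices of the particles in $3Q$, and suppose there are $n\ge2$ of them. Divide $3Q$ into $k^d$ equal subcubes, where $k=\lfloor(n/2)^{1/d}\rfloor$. Fix also the assignment of these particles to subcubes. At least $n/2$ particles share their subcube with another, and $k^d\gtrsim n$.

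On this part of configuration space, each of the $n$ particles ranges over its whole subcube, and $\theta_Q$ does not depend on its position. For each ordered pair $i\ne j$ in a common subcube $q$, apply Lemma 9 to $\psi$ in the variable $x_j$. Take $z=x_i$ and $\alpha=\beta/N$, and choose $v$ so that $v+\alpha\nabla g(x_j-x_i)=-\nabla_iH$. This $v$ does not depend on $x_j$.

Weight each inequality by $1/(n(q)-1)$, so that each $|\nabla_j\psi|^2$ and each $|\nabla_iH|^2\psi^2$ has total weight at most one. Summing over pairs, and then over all the parts, gives

$$\mathbb E_F\Big[\theta_Q\frac{n(3Q)(n(3Q)-1)}{N\lambda^d}\Big]\lesssim\sum_i\int\theta_Q\mathbf 1_{3Q}(x_i)\,\Gamma_i\,d\sigma.\tag{4.3}$$

Apply (4.2) with $\chi=1$ on $3Q$, supported inside $5Q$, and $|\nabla\chi|\lesssim1/\lambda$. By bounded overlap, the sum of (4.3) over cubes of side $\lambda$ is $\lesssim I+\lambda^{-2}\mathbb E_FY_\lambda$.

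If $x_i\in Q$ and $m_i$ satisfies (3.4), then $\theta_Q=1$ and $m_i(3Q)=(n(3Q)-1)/N$. Since $\lambda^{-s}=\lambda^2\lambda^{-d}$, we conclude that

$$\mathbb E_F\sum_iU_i^\sharp(x_i)\lesssim\sum_\lambda\big(\lambda^2I+\mathbb E_FY_\lambda\big).$$

For the other term, (3.4) implies $U_i\ge c\lambda^{-\gamma}$ on $Q$, so $\mu_i(Q)\lesssim\lambda^de^{-c\lambda^{-\gamma}}$. The contribution of scale $\lambda$ to $\sum_i\mu_i(U_i^\sharp)$ is therefore

$$\lesssim e^{-c\lambda^{-\gamma}}\sum_Qn(5Q)\,\mathbf 1\{n(5Q)\ge N\lambda^{s-\gamma}\}.$$

If $N\lambda^{s-\gamma}>1$, the indicator equals $\theta_Q$ and the expression is at most $Y_\lambda$. Otherwise $N\le\lambda^{-s}$, and it is $\lesssim\lambda^{-s}e^{-c\lambda^{-\gamma}}\lesssim\lambda$. Summing over $\lambda$ finishes the proof. ∎

### Crowded tails

**Lemma 11.** $\displaystyle\mathbb E_F\sum_i\big(W_i(x_i)+\mu_i(W_i)\big)\lesssim I+\mathbb E_F\sum_iU_i^\sharp(x_i)+\sum_R\mathbb E_FY_R$.

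*Proof.* If the shell $A_R$ contributes to $W_i$, then $\theta_R=1$, and so $N\le R^\kappa n_R$. Hence

$$\sum_i\mu_i(W_i)\lesssim\sum_R\theta_Rn_RR^{\kappa+p}e^{-cR^p}\lesssim\sum_RY_R,\qquad\sum_iW_i(x_i)\le\sum_R\theta_RR^pn(A_R).$$

Let $S_R=\{R/2\le|x|\le4R\}$. Take a smooth cutoff $\mathbf 1_{A_R}\le\zeta\le\mathbf 1_{S_R}$ with $|\nabla\zeta|\lesssim1/R$, and put $v(x)=\zeta(x)x$. This field has Lipschitz constant $O(1)$ and satisfies $|v(x)|\le|x|$. Therefore

$$|v(x)\cdot\nabla_xK+v(y)\cdot\nabla_yK|\lesssim(1+K(x,y))\big(\mathbf 1_{S_R}(x)+\mathbf 1_{S_R}(y)\big).$$

By (V) and the definition of $H$, we have pointwise

$$c\sum_i\zeta(x_i)|x_i|^p\le\sum_iv(x_i)\cdot\nabla V_0(x_i)\le\sum_i\zeta(x_i)|x_i||\nabla_iH|+C\sum_{x_i\in S_R}(1+U_i(x_i)).$$

Since $p\ge2$, Young's inequality gives

$$R^pn(A_R)\lesssim\sum_{x_i\in S_R}\big(|\nabla_iH|^2+1+U_i(x_i)\big).$$

Multiply by $\theta_R$ and integrate against $F$. Apply both parts of (4.2), with $\chi=1$ on $S_R$, supported in $\{R/4\le|x|\le8R\}$, and $|\nabla\chi|\lesssim1$. This is allowed because $n_R$ does not change as $x_i$ moves within the support of $\chi$.

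The terms containing neither $\nabla_if$ nor $U_i^\sharp$ sum to $O(\mathbb E_FY_R)$, because $R_0\le R^{p-1}$. The supports have bounded overlap as $R$ varies, so summing over $R$ proves the lemma. ∎

### The entropy cost of crowding

**Lemma 12.** *Let $(S_a)$ be countably many disjoint subsets of $\mathbb R^d$, and let $w\ge0$ be a function. Let $\tau>0$, $k_0\ge\tau N$ and $\ell\ge0$. Suppose that any $k\ge k_0$ points in a single $S_a$ satisfy $\frac1N\sum_{i<j}K(x_i,x_j)\ge\ell k$. Suppose also that*

$$\sum_a\epsilon_a\le\frac12,\qquad\text{where }\ \epsilon_a=\frac{e^{1+b-\ell}}\tau\int_{S_a}e^w\,d\nu .$$

*Then $Y=\sum_a\mathbf 1\{n(S_a)\ge k_0\}\sum_{x_j\in S_a}w(x_j)$ satisfies $\mathbb E_FY\le D+1$.*

*Proof.* With $J$ ranging over subsets of $\{1,\dots,N\}$,

$$e^Y\le\prod_a\Big(1+\sum_{|J|\ge k_0}\prod_{j\in J}\mathbf 1_{S_a}(x_j)e^{w(x_j)}\Big).$$

Expand the product. Only terms with disjoint index sets survive. In each such term, condition on the particles not involved and use (2.1). Since $\binom Nk\le(e/\tau)^k$ for $k\ge k_0$, we obtain

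$$\mathbb E_Pe^Y\le\prod_a\Big(1+\sum_{k\ge1}\epsilon_a^k\Big)\le e .$$

Now apply (DV). ∎

For $Y_R$, use the single set $\{|x|\ge R/8\}$, with $\tau=R^{-\kappa}$, $k_0=\tau N$, $\ell=0$ and $w=c_1R^p$ for a small constant $c_1$. The hypothesis holds for small $\delta$, by the tail bound on $\nu$. Hence $\mathbb E_FY_R\lesssim(D+1)/R$.

For $Y_\lambda$, split the cubes $5Q$ into $8^d$ families of disjoint cubes. Take $\tau=\lambda^{s-\gamma}$ and $k_0=\max(2,\tau N)$. Any $k\ge k_0$ points in $5Q$ have energy $\gtrsim k(k-1)\lambda^{-s}/N$, so we may take $\ell=c_2\lambda^{-\gamma}$. Put

$$w=\frac\ell2\big(1+\lambda^2\langle x\rangle^{p-1}\big).$$

For small $\delta$ we have $\int e^wd\nu\lesssim e^{\ell/2}$, so $\sum_a\epsilon_a\le C\lambda^{-s}e^{-\ell/2}\le1/2$. Hence $\mathbb E_FY_\lambda\lesssim\lambda^\gamma(D+1)$.

Sum these bounds over $R$ and $\lambda$, and insert them in Lemmas 10 and 11. Then (4.1) becomes

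$$\sum_i\mathbb E_P\operatorname{Ent}_i(f^2)\le C_\delta I+C\delta^\gamma(D+1).$$

Since $C$ does not depend on $\delta$, this proves Proposition 7. ∎

## 5. Proofs of Theorem 1 and Corollary 2

It suffices to prove, with uniform constants, a Poincaré inequality and a defective LSI

$$\operatorname{Ent}_P(f^2)\le C\,\mathbb E_P|\nabla f|^2+\Lambda\,\mathbb E_Pf^2.\tag{5.1}$$

Indeed, one then applies (5.1) to $f-\mathbb E_Pf$ and uses (Ro).

**The case $N\ge N_0$.** Theorem 3 and Proposition 7, with $\varepsilon=1/(3C_0)$, give (5.1) with $\Lambda=1/2$.

Let $a$ be a median of $f$ under $P$, and let $h=(f-a)_\pm$. Since $P(h\ne0)\le1/2$, Jensen's inequality gives $\operatorname{Ent}_P(h^2)\ge(\log2)\,\mathbb E_Ph^2$. As $\log2>1/2$, (5.1) yields $\mathbb E_Ph^2\lesssim\mathbb E_P|\nabla h|^2$. Adding the two signs proves the Poincaré inequality.

**The case $N<N_0$.** Here constants may depend on $N$. Let $F=f^2P$ be a probability measure, and let $F^{(i)}$ be its conditional law of $x_i$ given the other coordinates. The normalizing constant of $P$ relative to $\nu^{\otimes N}$ is at most one, and $\nu(e^{-U_i})\ge e^{-b}$. Tensorization of entropy for $\nu^{\otimes N}$ therefore gives

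$$D(F\|P)\le\sum_i\mathbb E_F\big[D(F^{(i)}\|\nu)+U_i(x_i)\big]\le\sum_i\mathbb E_P\operatorname{Ent}_i(f^2)+bN .$$

With Proposition 7, this proves (5.1) for some finite $\Lambda$.

Put $t=2(\Lambda+1)$. Since $d\ge2$, the set of collision-free configurations is open and connected. By (2.1), it compactly contains a connected smooth domain $\Omega$, depending only on the parameters, with $P(\Omega^c)\le e^{-t}$.

The density of $P$ is bounded above and below on $\Omega$. So $h=f-a$ satisfies $\int_\Omega h^2dP\lesssim\mathbb E_P|\nabla f|^2$ for a suitable constant $a$. By (DV) and (5.1),

$$t\int_{\Omega^c}h^2dP\le\operatorname{Ent}_P(h^2)+(\log2)\,\mathbb E_Ph^2\le C\,\mathbb E_P|\nabla f|^2+\frac t2\,\mathbb E_Ph^2 .$$

These two bounds give the Poincaré inequality. This proves Theorem 1 on $\mathbb R^d$.

**The torus.** The periodic kernel $g_{\mathbb T}$ has Fourier coefficients $c_{d,s}|k|^{s-d}>0$ for $k\ne0$. It is smooth away from $0$, and $g_{\mathbb T}-g$ is smooth near $0$. Take $K=\beta(g_{\mathbb T}-\min g_{\mathbb T})$, $V_0=0$ and $V_1=V$, and replace $\langle x\rangle$ by $1$. Then (K1), (K2) and (3.1)–(3.3) hold as before. There are three changes to the proof.

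1. We take $W=0$ and omit Lemma 11 and the variables $Y_R$. Inequality (3.6) follows directly from (3.2).
2. In Step 2 of Lemma 8 we take $\mathbb B=\mathbb T^d$.
3. In Lemma 10 we have $-\nabla_iH=v+\alpha\nabla g(x_j-x_i)+O(1)$. This adds $C\,\mathbb E_F[\theta_Qn(3Q)]$ to the right side of (4.3). The sum of these terms over $Q$ is $O(\mathbb E_FY_\lambda)$, which that proof already allows.

The rest is unchanged. ∎

**Proof of Corollary 2.** By (V), $\mu\le Ce^{-c|x|^p}$. If $s>0$, then $g*\mu$ is bounded. If $s=0$, then $g*\mu+\log\langle x\rangle$ is bounded, by $K\ge0$ and (2.5). In both cases $-\log\mu-\beta g*\mu$ satisfies (V), with constants depending only on $d,s,\beta,p,L$. Theorem 1 applies. ∎
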